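# Extremal discs in non-convex strongly pseudoconvex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the boundary behaviour of extremal discs for the Kobayashi metric and the Lempert function in an arbitrary smooth strongly pseudoconvex domain. Every such disc is an immersion, and it is smooth up to the boundary and stationary outside a closed subset of the circle of dimension less than one. This set is empty in strictly starlike domains. It can be a Cantor set of dimension arbitrarily close to one, even in real algebraic domains diffeomorphic to a ball. We deduce that the Kobayashi metric is always locally semiconcave off the zero section, and that it is subanalytic on strictly starlike domains with real analytic boundary.

## 1. Introduction

Let $E$ be the unit disc and $m$ the normalized arc length on $\partial E$. Put $z\cdot w=\sum z_jw_j$. The Kobayashi metric and the Lempert function of a domain $D\subset\mathbb C^n$ are
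$$\kappa_D(z;X)=\inf\{|\alpha|:\varphi\in\mathcal O(E,D),\ \varphi(0)=z,\ \alpha\varphi'(0)=X\},$$
$$\ell_D(z,z')=\inf\{|\sigma|:\varphi\in\mathcal O(E,D),\ \varphi(0)=z,\ \varphi(\sigma)=z'\}.$$
We call $\varphi\in\mathcal O(E,D)$ a *$\kappa$-geodesic* if $\kappa_D(\varphi(0);\varphi'(0))=1$, and an *$\ell$-geodesic* if $\ell_D(\varphi(0),\varphi(\sigma))=|\sigma|$ for some $\sigma\ne0$. An *extremal disc* is a mapping of either kind, composed with an automorphism of $E$.

Throughout, $D$ is a bounded strongly pseudoconvex domain with $C^\infty$ boundary. We fix a smooth defining function $\rho$, strictly plurisubharmonic in a neighbourhood $U$ of $\bar D$, and write $\rho_z=(\partial\rho/\partial z_j)_j$. Since $D$ is taut, the infima above are attained and $\kappa_D$, $\ell_D$ are continuous (see [JP]).

A disc $\varphi\in\mathcal O(E,D)\cap C^1(\bar E)$ is *stationary* if $\varphi(\partial E)\subset\partial D$ and, for some continuous $p>0$ on $\partial E$, the mapping $\xi p(\xi)\rho_z(\varphi(\xi))$ extends holomorphically to $E$.

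**Theorem 1** (Lempert [L]). *If $D$ is strongly convex, then every extremal disc is smooth on $\bar E$ and stationary.*

Without convexity an extremal disc need not be extremal at any of its other points, and Lempert's argument breaks down. The following is known.

- Poletsky [Po] proved that $\varphi^*\in\partial D$ almost everywhere, and that the stationarity equation holds almost everywhere with some bounded measurable $p$ (see also Edigarian [E]). Here $\varphi^*$ denotes the radial limits.
- Pang [Pa] proved that a $\kappa$-geodesic is stationary, *provided* it is of class $C^1$ on $\bar E$ and attached to $\partial D$.
- Pflug and Zwonek [PZ] applied Pang's theorem to non-convex ellipsoids, where boundary regularity comes from explicit formulas. They found stationary discs that are not extremal, as well as data that have two geodesics and at which the metric is not differentiable.
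- Theorem 1 remains true for data close to $\partial D$ and almost complex tangential. See Bracci, Fornæss and Wold [BFW], who build on Huang [H].

We know of no earlier result that gives continuity of a general extremal disc at even one boundary point. Our aim is to settle the regularity problem for all extremal discs.

The first step identifies Poletsky's multiplier. Let $P(\lambda,\xi)=(1-|\lambda|^2)/|\xi-\lambda|^2$. For a non-constant $\varphi\in\mathcal O(E,D)$ put
$$d\nu=\frac1{2\pi}\Delta(\rho\circ\varphi)\,dA,\qquad w(\xi)=w_\varphi(\xi)=\frac12\int_EP(\mu,\xi)\,d\nu(\mu)\in(0,\infty].\tag{1}$$
We call $\varphi$ *almost stationary* if $\varphi^*\in\partial D$ a.e. and there is $\tilde\varphi\in H^\infty(E,\mathbb C^n)$ such that
$$\tilde\varphi^*(\xi)=\xi\,p(\xi)\,\rho_z(\varphi^*(\xi))\ \text{ a.e., where } p=1/w,\qquad\text{and}\qquad\tilde\varphi\cdot\varphi'\equiv1.\tag{2}$$

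**Proposition 2.** *Every extremal disc is almost stationary. In particular, it is an immersion.*

Our main result is the following.

**Theorem 3.** *There are a compact set $K\subset D$ and constants $c>0$, $d<1$, depending only on $D$, with the following property. For every extremal disc $\varphi$, and more generally for every almost stationary one, there is a closed set $\Sigma=\Sigma_\varphi\subset\partial E$ such that:*

(i) *$\varphi$ and $\tilde\varphi$ extend smoothly to $\bar E\setminus\Sigma$. On $\partial E\setminus\Sigma$ the mapping $\varphi$ takes values in $\partial D$, and (2) holds with a smooth positive $p$. If $\partial D$ is real analytic, then $\varphi$ extends holomorphically across $\partial E\setminus\Sigma$.*

(ii) *If $\xi\in\Sigma$, then $\varphi(r\xi)\in K$ for all $r$ close to $1$, and $\varphi$ has no radial limit at $\xi$.*

(iii) *The upper Minkowski dimension of $\Sigma$, and hence its Hausdorff dimension, is at most $d$.*

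(iv) *$c\le(1-|\lambda|^2)\,\kappa_D(\varphi(\lambda);\varphi'(\lambda))\le1$ on $E$. The middle term tends to $1$ as $\varphi(\lambda)\to\partial D$, uniformly in $\varphi$.*

**Corollary 4.** *For an extremal disc the following are equivalent: it is proper; it has a radial limit at every point; it has finite area (with multiplicity); it is smooth on $\bar E$ and stationary.*

Thus extremal discs behave like universal coverings of finitely connected planar domains, and $\Sigma$ plays the role of the limit set. No topological assumption on $D$ removes this set, and $d$ cannot be chosen independently of $D$.

**Theorem 5.** *Let $n\ge2$, $d<1$, $Q(z)=z_1z_2(z_1-z_2)$ and $a(t)=4t^2-10t+7$. If $R$ is large and $N\ge N(R)$, then*
$$D=\{z\in\mathbb C^n:\ a(\operatorname{Re}Q(z))\,|z|^6+N(\operatorname{Im}Q(z))^2<R\}$$
*is a smooth strongly pseudoconvex domain, $\bar D$ is diffeomorphic to a closed ball, and $D$ has a $\kappa$-geodesic $\varphi$ for which $\Sigma_\varphi$ is a Cantor set of Hausdorff dimension greater than $d$.*

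We turn to the metric itself. Nikolov, Pflug and Thomas [NPT] proved that $\kappa_D$ and $\ell_D$ are locally Lipschitz. We obtain second order information. A function $F$ is *locally semiconcave* if near each point $F(x)-C|x|^2$ is concave for some $C$.

**Theorem 6.** *The function $\kappa_D$ is locally semiconcave on $D\times(\mathbb C^n\setminus\{0\})$, and so is $\ell_D$ off the diagonal. In particular, both have second order Taylor expansions almost everywhere. If $\kappa_D(z;X)=1$, then*
$$\frac{d}{dt}\Big|_{t=0+}\kappa_D(z+th;X+tY)=\min_\varphi\ \operatorname{Re}\big(\tilde\varphi(0)\cdot Y+\tilde\varphi'(0)\cdot h\big),\tag{3}$$
*where $\varphi$ runs over the $\kappa$-geodesics with $\varphi(0)=z$, $\varphi'(0)=X$. Hence $\kappa_D$ is differentiable at $(z,X)$ if and only if all of them have the same pair $(\tilde\varphi(0),\tilde\varphi'(0))$.*

Formula (3) is the general form of the link between competing geodesics and corners of the metric that was observed in [PZ].

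Finally, the full conclusion of Theorem 1 holds under a hypothesis much weaker than convexity.

**Theorem 7.** *Suppose that a vector field $V$, holomorphic near $\bar D$, satisfies $\operatorname{Re}(\rho_z\cdot V)>0$ on $\partial D$. Then every extremal disc is smooth on $\bar E$ and stationary. If moreover $\partial D$ is real analytic, then $\kappa_D$ is subanalytic. In particular, it is then real analytic outside a closed nowhere dense subanalytic subset of $D\times\mathbb C^n$.*

With $V(z)=z$ this covers strictly starlike domains. By the Hopf lemma, it covers all balanced strongly pseudoconvex domains.

## 2. Proof of Proposition 2

The letters $c,C$ denote positive constants, which in Sections 2 and 3 depend only on $\rho$ unless stated otherwise. We write $P[\,\cdot\,]$ for the Poisson integral and $g$ for the positive Green function of $E$, so that
$$1-e^{-2g(\lambda,\mu)}=\frac{(1-|\lambda|^2)(1-|\mu|^2)}{|1-\bar\lambda\mu|^2}.$$
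Strict plurisubharmonicity gives $d\nu\asymp|\varphi'|^2dA$. We put $\delta=-\rho\circ\varphi$.

If $\gamma\in\operatorname{Aut}E$, then $w_{\varphi\circ\gamma}=|\gamma'|\,w_\varphi\circ\gamma$, and $\xi\gamma'/\gamma=|\gamma'|$ on $\partial E$. Therefore $\varphi\circ\gamma$ is almost stationary whenever $\varphi$ is, and
$$\widetilde{\varphi\circ\gamma}=(\tilde\varphi\circ\gamma)/\gamma'.\tag{4}$$

**Lemma 8.** *Let $\varphi\in\mathcal O(E,D)$ and $\varphi^*\in\partial D$ a.e. Then:*

(a) $(1-|\lambda|^2)^2|\varphi'(\lambda)|^2\le P[\,|\varphi^*-\varphi(\lambda)|^2](\lambda)\le C\delta(\lambda)$.

(b) *$\delta(\lambda)\asymp\int_E(1-e^{-2g(\lambda,\mu)})\,d\nu(\mu)$. In particular, $\delta(\lambda)\asymp\delta(\lambda')$ if the pseudohyperbolic distance of $\lambda$ and $\lambda'$ is at most $\frac12$.*

(c) *If $w(\xi)<\infty$, then $\varphi^*(\xi)$ exists and*
$$\delta(r\xi)+|\varphi^*(\xi)-\varphi(r\xi)|^2\le Cw(\xi)(1-r),\qquad0\le r<1.$$
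*Moreover, $\delta(r\xi)/(1-r)\to2w(\xi)$ and $|\varphi^*(\xi)-\varphi(r\xi)|^2/(1-r)\to0$ as $r\to1$.*

*Proof.* By the Riesz decomposition, $\delta(\lambda)=\int g(\lambda,\mu)\,d\nu(\mu)$. Assertions (a) and (b) are Möbius invariant, so let $\lambda=0$. If $\varphi=\sum c_k\lambda^k$, they follow from
$$\int_E|\varphi'|^2\log\frac1{|\mu|}\,dA=\frac\pi2\sum_{k\ge1}|c_k|^2,\qquad\int_E|\varphi'|^2(1-|\mu|^2)\,dA=\pi\sum_{k\ge1}\frac k{k+1}|c_k|^2.$$

(c) Since $|\xi-\mu|\le2|1-r\bar\xi\mu|$, we have
$$1-e^{-2g(r\xi,\mu)}\le8(1-r)P(\mu,\xi).$$
So (b) gives $\delta(r\xi)\le Cw(\xi)(1-r)$, and (a) gives $|\varphi'(r\xi)|^2\le Cw(\xi)/(1-r)$. Integration along the radius proves the inequality.

Put $B_r=\{g(r\xi,\cdot)>1\}$ and $B_r'=\{g(r\xi,\cdot)>\frac12\}$. On $B_r'$ we have $P(\cdot,\xi)\ge c/(1-r)$, and $B_r'$ leaves every compact subset of $E$ as $r\to1$. Since $w(\xi)<\infty$, it follows that $\nu(B_r')=o(1-r)$. The mean value inequality for $|\varphi'|^2$ now gives
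$$(1-r)^2|\varphi'(r\xi)|^2+\int_{B_r}g(r\xi,\mu)\,d\nu(\mu)\le C\nu(B_r')=o(1-r).$$
This yields the second limit. Outside $B_r$ we have $g(r\xi,\mu)\le C(1-r)P(\mu,\xi)$, and $g(r\xi,\mu)/(1-r)\to P(\mu,\xi)$ for each $\mu$. Dominated convergence yields the first limit. ∎

The scheme of the next two lemmas, a conformal reparametrization followed by the Hahn–Banach theorem, is Poletsky's [Po]. The new point is the exact weight $1/w$.

**Lemma 9.** *Let $\psi\in\mathcal O(E,U)$ with $\psi(0)\in D$, and let $\Omega$ be the component of $\{\rho\circ\psi<0\}$ containing $0$. Let $u\ge0$ be harmonic on $E$, with $\log(1/|\lambda|)\le u(\lambda)$ wherever $\rho(\psi(\lambda))=0$. Then*
$$\kappa_D(\psi(0);\psi'(0))\le e^{u(0)},\qquad\ell_D(\psi(0),\psi(\sigma))\le|\sigma|e^{u(\sigma)}\quad(\sigma\in\Omega).$$

*Proof.* By the maximum principle, $\Omega$ is simply connected. Let $\chi:\Omega\to E$ be a Riemann map with $\chi(0)=0$. The harmonic function $\log|\chi(\lambda)/\lambda|-u(\lambda)$ has non-positive upper limits at all points of $\partial\Omega$, so it is non-positive. The disc $\psi\circ\chi^{-1}$ gives both estimates. ∎

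In the rest of this section, either $\varphi$ is a $\kappa$-geodesic and $\sigma=0$, or $\varphi$ is an $\ell$-geodesic with parameter $\sigma\ne0$. Put $A=\{\xi:\varphi^*(\xi)\in\partial D\}$.

**Lemma 10.** *If $h\in H^\infty(E,\mathbb C^n)$, $\beta\in\mathbb C$ and $h(\sigma)=\beta\varphi'(\sigma)$, then*
$$\operatorname{Re}\beta\le\int_A\big(\operatorname{Re}\,\xi\rho_z(\varphi^*)\cdot h^*\big)^+\,\frac{P(\sigma,\xi)}{w(\xi)}\,dm(\xi).\tag{5}$$

*Proof.* For small $t>0$ put $\psi_t=\varphi+t\lambda h+\lambda c_t$. If $\sigma=0$, take $c_t=0$. Otherwise put $\sigma_t=\sigma(1-t\beta)$ and choose $c_t\in\mathbb C^n$ so that $\psi_t(\sigma_t)=\varphi(\sigma)$. Then $c_t=O(t^2)$.

Let $q_t=\rho(\psi_t^*)^+$. Boundedly and almost everywhere,
$$\frac{q_t}{2t}\longrightarrow q:=\mathbf 1_A\,\big(\operatorname{Re}\,\xi\rho_z(\varphi^*)\cdot h^*\big)^+.$$

Fix $r\in(0,1)$ and define $w_r$ as in (1), integrating over $rE$ only. This function is continuous and positive. As $t\to0$, the zeros of $\rho\circ\psi_t$ approach $\partial E$ uniformly, and the density of its Riesz measure $\nu_t$ converges uniformly on $rE$ to that of $\nu$. Hence, uniformly in such zeros $\lambda$,
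$$0\le P[q_t](\lambda)-\int_{rE}g(\lambda,\mu)\,d\nu_t(\mu)=P[q_t](\lambda)-\big(2w_r(\lambda/|\lambda|)+o(1)\big)\log\frac1{|\lambda|}.$$
Since $\|q_t\|_\infty=O(t)$ and $1/w_r$ is uniformly continuous, this gives
$$\log\frac1{|\lambda|}\le P\Big[\frac{q_t}{2w_r}\Big](\lambda)+o(t).$$

So Lemma 9 applies to $\psi_t$ with functions $u_t$ such that $u_t/t\to P[q/w_r]$ locally uniformly. By extremality, $|1+t\beta|\le e^{u_t(0)}$ if $\sigma=0$, and $1\le|1-t\beta|\,e^{u_t(\sigma_t)}$ otherwise. In both cases $\operatorname{Re}\beta\le P[q/w_r](\sigma)$. Now let $r\to1$. ∎

*Proof of Proposition 2.* By (4), it suffices to treat $\varphi$ as above. By (5), the assignment $\operatorname{Re}(\xi\rho_z(\varphi^*)\cdot h^*)\mapsto\operatorname{Re}\beta$ is a well defined linear functional on a subspace of real $L^1(m)$. It is dominated by the continuous sublinear functional $u\mapsto\int_Au^+P(\sigma,\cdot)w^{-1}dm$.

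The Hahn–Banach theorem represents it by a density $pP(\sigma,\cdot)$ with $0\le p\le\mathbf 1_A/w$. Put $\tilde\varphi^*=\xi p\rho_z(\varphi^*)$. Using both $(h,\beta)$ and $(ih,i\beta)$ we get
$$\beta=P[\tilde\varphi^*\cdot h^*](\sigma)\qquad\text{whenever }h(\sigma)=\beta\varphi'(\sigma).$$

Take $\beta=0$ and $h=(\lambda-\sigma)(1-\bar\sigma\lambda)\lambda^kv$, with $v\in\mathbb C^n$ and $k\ge0$. Then $\int\tilde\varphi^*\xi^{k+1}dm=0$, so $\tilde\varphi^*$ is the boundary function of some $\tilde\varphi\in H^\infty$. Taking $h\equiv\varphi'(\sigma)$ and $\beta=1$ gives $\tilde\varphi(\sigma)\cdot\varphi'(\sigma)=1$. Thus $\tilde\varphi\not\equiv0$, and $p>0$ a.e. Consequently $\varphi^*\in\partial D$ and $w<\infty$ a.e.

Consider the bounded holomorphic functions
$$\Phi_r(\lambda)=\tilde\varphi(\lambda)\cdot\frac{\varphi(\lambda)-\varphi(r\lambda)}{(1-r)\lambda}.$$
They converge to $\tilde\varphi\cdot\varphi'$ as $r\to1$. Taylor's formula for $\rho$ at $\varphi^*(\xi)$ gives
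$$\operatorname{Re}\Phi_r^*(\xi)=\frac{p(\xi)}{2(1-r)}\Big(\delta(r\xi)+O\big(|\varphi^*(\xi)-\varphi(r\xi)|^2\big)\Big).$$
By Lemma 8(c) and the inequality $pw\le1$, these functions converge boundedly a.e. to $pw$. Hence
$$\operatorname{Re}(\tilde\varphi\cdot\varphi')=P[pw]\le1.$$
Since $\tilde\varphi\cdot\varphi'$ equals $1$ at $\sigma$, we conclude that $\tilde\varphi\cdot\varphi'\equiv1$ and $pw=1$ a.e. ∎

## 3. Proof of Theorem 3

Unlike extremality, almost stationarity does not depend on a base point. For an almost stationary $\varphi$, Lemma 8(c) with $r=0$ gives
$$p\le\frac C{\delta(0)+|\varphi^*-\varphi(0)|^2}\quad\text{a.e.}\tag{6}$$
Together with (2) and (4), this implies
$$|\tilde\varphi(\lambda)|\le\frac{C(1-|\lambda|^2)}{\delta(\lambda)},\qquad(1-|\lambda|^2)|\varphi'(\lambda)|\ge c\,\delta(\lambda).\tag{7}$$

Estimate (6) lets us apply Pinchuk's scaling method although the discs do not stay near one boundary point.

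**Lemma 11.** *Let $\varphi_j$ be almost stationary discs with $\varphi_j(0)\to\partial D$, and let $\delta_j=-\rho\circ\varphi_j$. Then $\kappa_D(\varphi_j(0);\varphi_j'(0))\to1$. Moreover, along a subsequence and for some $b\in\bar E$,*
$$\frac{\delta_j(\lambda)}{\delta_j(0)}\longrightarrow\frac{1-|\lambda|^2}{|1-b\lambda|^2}\quad\text{locally uniformly in }E.$$

*Proof.* Write $z=(z_1,\hat z)$, and put $\rho_0(z)=2\operatorname{Re}z_1+|\hat z|^2$ and $S=\{\rho_0<0\}$.

We normalize $\rho$ at the boundary point nearest to $\varphi_j(0)$ by an affine map followed by a shear $z_1\mapsto z_1+(\text{quadratic form in }\hat z)$. This gives automorphisms $A_j$ of $\mathbb C^n$ such that $A_j^{\pm1}$ are quadratic with bounded coefficients, $A_j(\varphi_j(0))=(-\varepsilon_j,0)$, and $\rho_j:=\rho\circ A_j^{-1}=\rho_0+R_j$. Here $\delta_j(0)/\varepsilon_j\to2$ and, uniformly in $j$,
$$R_j=O(|z_1||z|+|z|^3),\qquad\partial_{z_1}R_j=O(|z|),\qquad\partial_{\hat z}R_j=O(|z_1|+|z|^2).\tag{8}$$

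We mostly omit the index $j$. Put $f=A_j\circ\varphi_j$, and transform $\tilde\varphi_j$ as a covector to get $\tilde f\in H^\infty$. Then $\tilde f\cdot f'=1$ and $\tilde f^*=\xi p\,(\rho_j)_z(f^*)$. With $\tau=(\varepsilon+|f^*|^2)^{1/2}$, Lemma 8(a) and (6) give
$$\int\tau^2\,dm\le C\varepsilon,\qquad p\le C\tau^{-2}.\tag{9}$$

Let $T(z)=(\varepsilon z_1,\sqrt\varepsilon\,\hat z)$ and $F=T^{-1}\circ f$. Since $\rho_j(f^*)=0$, we have $|\operatorname{Re}f_1^*|\le C\tau^2$. Hence $\hat F$ is bounded in $H^2$ and $\operatorname{Re}F_1^*$ is bounded in $L^1$, while $F_1(0)=-1$. So a subsequence converges locally uniformly to a mapping $F_\infty$. By the maximum principle, $F_\infty(E)\subset S$.

Kolmogorov's weak type inequality gives $m\{|F_1^*|>s\}\le C/s$. Since $|f_1^*|/\tau\le\min(1,\sqrt\varepsilon\,|F_1^*|)$, it follows that
$$\int\big(|f_1^*|/\tau+\tau\big)\,dm\to0.\tag{10}$$

We claim that $F_\infty$ is a $\kappa$-geodesic in $S$. Otherwise there are $t>1$ and a mapping $H$, holomorphic near $\bar E$, with $H(\bar E)\subset S$, $H(0)=(-1,0)$ and $H'(0)=tF_\infty'(0)$. Put
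$$h=T\circ\big(H+t\lambda(F'(0)-F_\infty'(0))\big).$$
Then $h(0)=f(0)$ and $h'(0)=tf'(0)$. For large $j$ we also have $\rho_0\circ h<0$, $h_1=O(\varepsilon)$ and $\hat h=O(\sqrt\varepsilon)$. The convexity of $\rho_0$ gives
$$2\operatorname{Re}\,(\rho_0)_z(f^*)\cdot(f^*-h)\ge\rho_0(f^*)=-R_j(f^*).$$
By (8), therefore,
$$\operatorname{Re}\,(\rho_j)_z(f^*)\cdot(f^*-h)\ge-C_H\big(|f_1^*|\tau+\tau^3\big).$$
Apply the mean value property to $\tilde f\cdot(f-h)/\lambda$ and use (9):
$$1-t=\int p\operatorname{Re}\,(\rho_j)_z(f^*)\cdot(f^*-h)\,dm\ge-C_H\int\big(|f_1^*|/\tau+\tau\big)\,dm.$$
This contradicts (10) and proves the claim.

The Cayley map $\zeta\mapsto(-(1+\zeta_1),\sqrt2\,\hat\zeta)/(1-\zeta_1)$ takes the unit ball onto $S$ and $0$ to $(-1,0)$. It pulls $\rho_0$ back to $-2(1-|\zeta|^2)/|1-\zeta_1|^2$. Under it, $F_\infty$ corresponds to $\lambda\mapsto\lambda e$ with $|e|=1$. Since $\delta_j/\delta_j(0)\to-\frac12\rho_0\circ F_\infty$, the second assertion follows with $b=e_1$.

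Finally, choose $\kappa$-geodesics $\psi_j$ with $\psi_j(0)=\varphi_j(0)$ and $\varphi_j'(0)=k_j\psi_j'(0)$, where $k_j=\kappa_D(\varphi_j(0);\varphi_j'(0))$. By Proposition 2, the argument applies to $\psi_j$ with the same scaling maps. Both limits are $\kappa$-geodesics in $S$, so $k_j\to1$. ∎

For $|b|\le1$, the values of $|1-b\lambda|^2/(1-|\lambda|^2)$ at $\pm\frac12$ add up to at least $\frac83$. So by Lemma 11 there is $\varepsilon_0>0$ such that every almost stationary disc satisfies
$$\delta(0)<\varepsilon_0\ \Longrightarrow\ \frac1{\delta(-\frac12)}+\frac1{\delta(\frac12)}\ge\frac5{2\delta(0)}.$$

Put $r_k=(3^k-1)/(3^k+1)$ and $y_k(\xi)=1/\delta(r_k\xi)$. An automorphism of $E$ takes $-\frac12,0,\frac12$ to $r_{k-1}\xi,r_k\xi,r_{k+1}\xi$. Thus, for $k\ge1$,
$$y_k>1/\varepsilon_0\ \Longrightarrow\ y_{k-1}+y_{k+1}\ge\tfrac52y_k.\tag{11}$$
Define $\Sigma$ as the complement in $\partial E$ of the open set of those $\xi$ for which
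$$y_k(\xi)>\max\{y_{k-1}(\xi),1/\varepsilon_0\}\quad\text{for some }k\ge1.\tag{12}$$

**Lemma 12.** *Let $\alpha=\frac12\log_3\frac32$.*

(a) *If (12) holds with a given $k$, then for $0\le r<1$,*
$$\delta(r\xi)\le C_k(1-r)^{2\alpha},\qquad|\varphi'(r\xi)|\le C_k(1-r)^{\alpha-1},$$
*where $C_k$ depends only on $\rho$ and $k$. Hence $\varphi$ is $\alpha$-Hölder near $\xi$ in $\bar E$ and maps an arc about $\xi$ into $\partial D$.*

(b) *If $\xi\in\Sigma$, then $\delta(r_k\xi)\ge\varepsilon_0$ for all large $k$, and for all $k\geq0$ if $\delta(0)\ge\varepsilon_0$. Moreover, $\varphi$ has no radial limit at $\xi$.*

*Proof.* (a) By (11) and induction, $y_{l+1}>\frac32y_l$ for all $l\ge k$. Lemma 8(b) gives the first estimate, and Lemma 8(a) the second. They hold on an arc, because (12) is an open condition. The Hardy–Littlewood lemma gives Hölder continuity.

(b) Here $y_k\le\max\{y_{k-1},1/\varepsilon_0\}$ for all $k\geq1$. If all $y_k$ exceeded $1/\varepsilon_0$, they would decrease to a positive limit, contrary to (11). So some $y_k$ is at most $1/\varepsilon_0$, and then so are all later ones.

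By (7), $(1-r_k)|\varphi'(r_k\xi)|$ does not tend to $0$. A radial limit would be a non-tangential limit by Lindelöf's theorem, and this contradicts Cauchy's estimate. ∎

To pass from Hölder continuity to smoothness we follow [L] and use two known facts.

**Theorem 13.** (a) (Webster [W]) *The set $M=\{(z,[\rho_z(z)]):z\in\partial D\}$ is a totally real submanifold of $\mathbb C^n\times\mathbb P^{n-1}$.*

(b) (see Chirka [Ch]) *Suppose that a holomorphic mapping of a half-disc is continuous up to the diameter and maps it into a smooth totally real submanifold. Then it is smooth up to the diameter. If the submanifold is real analytic, the mapping extends holomorphically across the diameter.*

*Proof of Theorem 3.* (i) Let $\xi_0\notin\Sigma$. We may assume that $\rho_{z_1}(\varphi(\xi_0))\ne0$. By Lemma 12(a) and Privalov's theorem, there is $B\in\mathcal O(E)\cap C(\bar E)$ with $e^{-B}\xi\rho_{z_1}(\varphi)>0$ on an arc about $\xi_0$.

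The bounded function $e^{-B}\tilde\varphi_1$ is positive a.e. on this arc, so it extends holomorphically across it. Let $l\ge0$ be its order of vanishing at $\xi_0$. Near $\xi_0$, the function $p/(\xi-\xi_0)^l$ then agrees a.e. with a continuous function without zeros.

The mapping $\tilde\varphi/(\lambda-\xi_0)^l$ lies in the Smirnov class and has bounded boundary values, so it is bounded. Its boundary values are continuous and non-zero near $\xi_0$. Thus $(\varphi,[\tilde\varphi])$ is continuous near $\xi_0$ in $\bar E$, holomorphic inside, and maps an arc into $M$. Theorem 13 gives the regularity of $\varphi$.

By (2), $p\,\xi\rho_z(\varphi)\cdot\varphi'=1$ a.e. on this arc. Since $p$ is bounded, it agrees there with a smooth positive function. Hence $\tilde\varphi$ is also smooth up to the arc.

(ii) This follows from Lemmas 12(b) and 8(b), with $K=\{\rho\le-c\varepsilon_0\}$.

(iii) Suppose $\Sigma\ne\emptyset$. By (i) and (ii), $\Sigma$ is the set where $\varphi$ has no non-tangential limit. So we may reparametrize and assume $\delta(0)\ge\varepsilon_0$.

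Divide $\partial E$ triadically, and call an arc *marked* if it meets $\Sigma$. For a marked arc $I$ with $m(I)=3^{-k}$, choose $\xi_I\in I\cap\Sigma$. Let $\Delta_I$ be the disc with centre $\lambda_I=r_k\xi_I$ and radius $(1-r_k)/2$. These discs have bounded overlap. By Lemma 12(b), (7) and the mean value inequality, $\nu(\Delta_I)\ge c$.

If $J\subset I$ is marked and $\mu\in\Delta_J$, then $1-e^{-2g(\lambda_I,\mu)}\ge c\,m(J)/m(I)$. Lemma 8(b) therefore gives
$$\sum_{J\subset I,\ J\text{ marked}}\frac{m(J)}{m(I)}\le C\delta(\lambda_I)\le C_0.$$
Fix an integer $s\ge C_0$. If all $3^s$ descendants of $I$ that lie $s$ generations below it were marked, the sum would be at least $s+1$. So generation $js$ contains at most $(3^s-1)^j$ marked arcs. This proves (iii) with $d=\log(3^s-1)/\log3^s$.

(iv) By (4) we may take $\lambda=0$. Near $\partial D$ apply Lemma 11. Elsewhere apply (7) and the inequality $\kappa_D(z;X)\ge c|X|$. ∎

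*Proof of Corollary 4.* If $\Sigma=\emptyset$, all four conditions hold. If $\xi\in\Sigma$, then $\varphi$ is not proper and has no radial limit at $\xi$. The proof of (iii) also gives infinitely many discs of bounded overlap with $\nu(\Delta_I)\ge c$, so the area is infinite. ∎

## 4. Proof of Theorem 5

Write $Q=t+is$ and $\Psi=a(t)|z|^6+Ns^2$. Since $a\ge\frac34$, we have $|z|^6<\frac43R$ and $s^2<R/N$ on $D$.

**Lemma 14.** *If $R$ is large and $N\ge N(R)$, then $D$ is smooth and strongly pseudoconvex, and $\bar D$ is diffeomorphic to a closed ball.*

*Proof.* For $0\le\tau\le1$, define $\Psi_\tau$ by replacing $a$ with $a_\tau=(1-\tau)a+\tau$. Let $z\ne0$ be a critical point of $\Psi_\tau$. Differentiation in the directions $iz$ and $z$ gives
$$s\,(a_\tau'|z|^6-2Nt)=0,\qquad(ta_\tau'+2a_\tau)|z|^6+2Ns^2=0.$$
If $s\ne0$, these imply $Nt^2+a_\tau|z|^6+Ns^2=0$, which is impossible. So $s=0$ and $(1-\tau)(t-1)(8t-7)+\tau=0$, whence $\frac78\le t\le1$.

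Furthermore, $t^{-1/3}z$ is a critical point of $|z|^6$ on the smooth algebraic set $\{Q=1\}$, where this polynomial has finitely many critical values. So the critical values of $\Psi_\tau$ are bounded independently of $\tau$ and $N$.

For large $R$, the compact sets $\{\Psi_\tau\le R\}$ are therefore smoothly bounded and mutually diffeomorphic. The function $\Psi_1$ is homogeneous of degree $6$ and positive off the origin, so $\{\Psi_1\le R\}$ is diffeomorphic to a closed ball.

The Levi form of $a(t)|z|^6$ is positive definite in a punctured neighbourhood of $0$, because it differs from that of $7|z|^6$ by $O(|z|^7)$. At every $z\ne0$ it is positive on $\ker dQ$. The Levi form of $Ns^2$ is $\frac N2|dQ|^2$. By compactness, $\Psi$ is strictly plurisubharmonic on $\{0<|z|^6\le2R\}$ for large $N$. ∎

Put
$$\pi(z)=\frac{z_2}{z_1},\qquad h(\zeta)=\frac{(1+|\zeta|^2)^3}{|\zeta(1-\zeta)|^2},\qquad G_R=\{\zeta\in\mathbb C\setminus\{0,1\}:h(\zeta)<R\}.$$
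For large $R$, the set $G=G_R$ is a domain bounded by three disjoint analytic curves. These domains exhaust $\mathbb C\setminus\{0,1\}$.

**Lemma 15.** *For large $N$, we have $\kappa_D\ge\pi^*\kappa_G$ at all points of $D\cap\{Q=1\}$.*

*Proof.* We use Ahlfors' lemma [A]. Let $M\ge0$ be continuous on $E$. Suppose that near each point where $M>0$ there is a positive $C^2$ function $M'\le M$, equal to $M$ at that point, with $\Delta\log M'\ge4M'^2$. Then $M\le1/(1-|\lambda|^2)$.

Put $u=t-1$. For $|u|\le\frac18$,
$$t^2a(t)=1+u^2(1+6u+4u^2)\ge1+u^2/4.$$
For such $u$ we also have $Q\neq0$ and $|z|^6\ge|Q|^2h(\pi(z))$. So $(1+u^2/4)\,h\circ\pi<R$ on $D\cap\{|u|\le\frac18\}$.

Thus $\pi$ maps this set into $G$. It maps the part where $|u|\ge\frac1{24}$ into $G''=G_{R/(1+2\theta)}$, for an absolute constant $\theta>0$. Let $G'=G_{R/(1+\theta)}$. Since $G''\Subset G'\Subset G$, there is $\eta>0$ with $\kappa_{G'}\ge e^{2\eta}\kappa_G$ on $\overline{G''}$.

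Let $M_0$ be the Kobayashi metric of the ball $\{|z|^6<2R\}$. Choose $T>\eta$ so that $e^{\eta-T}\pi^*\kappa_{G'}\le\frac12M_0$ on the compact set
$$\{|z|^6\le\tfrac43R,\ |u|\le\tfrac18,\ \pi(z)\in\overline{G''}\}.$$
Choose a smooth even function $\chi\le-\eta$ with $\chi(\frac1{12})=-\eta$ and $\chi(\frac1{24})=\chi(\frac18)=-T$. Let $L\ge\frac12\max_{[-1,1]}|\chi''|$. None of these choices depends on $N$. Take $N\ge LR/\eta$, so that $Ls^2\le\eta$ on $D$, and define
$$M_1=\pi^*\kappa_G\quad\text{on }D\cap\{|u|\le\tfrac1{12}\},$$
$$M_2=e^{\chi(u)+Ls^2}\pi^*\kappa_{G'}\quad\text{on }D\cap\{\tfrac1{24}\le|u|\le\tfrac18\}.$$

The exponent in $M_2$ is non-positive and plurisubharmonic. So the pull-back of each of $M_0,M_1,M_2$ by a holomorphic disc satisfies $\Delta\log M_i\ge4M_i^2$ wherever it is positive.

At $|u|=\frac1{12}$ we have $M_2\ge e^\eta M_1$. At $|u|=\frac1{24}$ and $|u|=\frac18$ we have $M_2\le\frac12M_0$. Hence the pointwise maximum $M$ of those $M_i$ that are defined is continuous on $D\times\mathbb C^n$. At each point it is attained by a metric defined in a whole neighbourhood. Ahlfors' lemma gives $M\le\kappa_D$. ∎

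*Proof of Theorem 5.* Let $\omega:E\to G$ be a universal covering, and put
$$\varphi=\big(\omega(1-\omega)\big)^{-1/3}(1,\omega,0,\dots,0).$$
Then $Q\circ\varphi=1$ and $\Psi\circ\varphi=h\circ\omega<R$, so $\varphi(E)\subset D$. By Lemma 15,
$$\kappa_D(\varphi;\varphi')\ge\kappa_G(\omega;\omega')=\frac1{1-|\lambda|^2}.$$
So $\varphi$ is a $\kappa$-geodesic, and it is even extremal at each of its points.

The covering group is a Fuchsian Schottky group of rank two, and its limit set $\Lambda$ is a Cantor set. The mapping $\omega$ extends across $\partial E\setminus\Lambda$ with values in $\partial G$, while $\omega^{-1}(\omega(0))$ accumulates at each point of $\Lambda$. By Theorem 3, $\Sigma_\varphi=\Lambda$.

Let $\beta_R$ be the bottom of the spectrum of $G_R$ for the metric of curvature $-1$. By the Patterson–Sullivan theorem (see [S]), if $\beta_R<\frac14$, then $d_R=\dim_H\Lambda$ exceeds $\frac12$ and $\beta_R=d_R(1-d_R)$.

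Points have zero capacity. So there are test functions on $\mathbb C\setminus\{0,1\}$ that equal $1$ on a fixed disc and have arbitrarily small Dirichlet integral. The hyperbolic area of that disc in $G_R$ is at least its hyperbolic area in $\mathbb C\setminus\{0,1\}$. Hence $\beta_R\to0$ and $d_R\to1$ as $R\to\infty$. ∎

## 5. Proofs of Theorems 6 and 7

Constants may now also depend on a compact set containing $\varphi(0)$. By (6), $\|\tilde\varphi\|_\infty\le C$.

**Lemma 16.** *If $\kappa$-geodesics $\varphi_j$ converge locally uniformly to $\varphi$ and $\varphi(0)\in D$, then $\varphi$ is a $\kappa$-geodesic and $\tilde\varphi_j\to\tilde\varphi$ locally uniformly.*

*Proof.* The first assertion follows from tautness. Along a subsequence, $\tilde\varphi_j\to\psi$ and $p_j\to q$ weak-$*$, and $\psi\cdot\varphi'\equiv1$.

Choose a closed arc $I$ on which $\varphi$ satisfies (12) with one fixed $k$. For large $j$ so does $\varphi_j$, and Lemma 12(a) shows that $\varphi_j\to\varphi$ uniformly on $I$. Hence $\psi^*=\xi q\rho_z(\varphi)$ on $I$. Since $\varphi$ is smooth up to $I$, we get $q=(\xi\rho_z(\varphi)\cdot\varphi')^{-1}=p$ there. Thus $\psi=\tilde\varphi$. ∎

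*Proof of Theorem 6.* We begin with an observation. Let $\varphi$ be almost stationary, let $\eta$ be small, and let $\psi=\varphi+v+v_1$ be holomorphic, where
$$\tilde\varphi\cdot v\equiv0,\qquad\|v\|_\infty=O(\eta),\qquad\|v_1\|_\infty=O(\eta^2).$$
By (2), $\rho(\psi^*)\le C\eta^2$ a.e. By Lemma 8(b), $\rho\circ\psi\le-c$ for $|\lambda|\le\frac12$. The maximum principle gives $\rho\circ\psi\le C\eta^2+c\log|\lambda|$ for $\frac12\le|\lambda|<1$. Therefore
$$\psi\big((1-C\eta^2)E\big)\subset D.\tag{13}$$

Now let $\varphi$ be a $\kappa$-geodesic with $\varphi(0)=z$ and $\varphi'(0)=X$, and let $\eta=|h|+|Y|$ be small. Put
$$\alpha_0=\tilde\varphi(0)\cdot h,\qquad\beta=\tilde\varphi(0)\cdot Y+\tilde\varphi'(0)\cdot h.$$
Let $e$ and $u$ be the first order Taylor polynomials at $0$ of $\varphi'$ and of $h+\lambda Y-(\alpha_0+\beta\lambda)\varphi'$, respectively. By (2), $\tilde\varphi\cdot e=1+O(\lambda^2)$ and $\tilde\varphi\cdot u=O(\lambda^2)$. So
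$$v=(\tilde\varphi\cdot e)\,u-(\tilde\varphi\cdot u)\,e\tag{14}$$
has the same $1$-jet at $0$ as $u$. Also $\tilde\varphi\cdot v\equiv0$ and $\|v\|_\infty\le C\eta$. It follows that
$$(\varphi+v)(\alpha_0)=z+h+O(\eta^2),\qquad(1+\beta)(\varphi+v)'(\alpha_0)=X+Y+O(\eta^2).$$
An affine mapping $v_1=O(\eta^2)$ removes both errors. By (13),
$$\kappa_D(z+h;X+Y)\le|1+\beta|(1+C\eta^2)\le1+\operatorname{Re}\beta+C\eta^2.\tag{15}$$

By (15) and homogeneity, $\kappa_D-C(|z|^2+|X|^2)$ is locally, for $X\neq0$, an infimum of affine functions. So $\kappa_D$ is locally semiconcave.

For $\ell_D$, let $\varphi$ be an $\ell$-geodesic with $\varphi(0)=z$ and $\varphi(\sigma)=z'$. If $(z,z')$ lies in a compact set off the diagonal, then $|\sigma|$ lies in a compact subset of $(0,1)$. Given small $h,h'$, put $\eta=|h|+|h'|$, $\alpha_0=\tilde\varphi(0)\cdot h$ and $\alpha_1=\tilde\varphi(\sigma)\cdot h'$.

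Use (14) with the affine mappings determined by
$$e(0)=\varphi'(0),\quad e(\sigma)=\varphi'(\sigma),\quad u(0)=h-\alpha_0\varphi'(0),\quad u(\sigma)=h'-\alpha_1\varphi'(\sigma).$$
After an affine correction of size $O(\eta^2)$, the disc $\varphi+v$ takes the values $z+h$ at $\alpha_0$ and $z'+h'$ at $\sigma+\alpha_1$. By (13),
$$\ell_D(z+h,z'+h')\le\left|\frac{\sigma+\alpha_1-\alpha_0}{1-\bar\alpha_0(\sigma+\alpha_1)}\right|+C\eta^2.$$
This gives semiconcavity as before. The second order expansions follow from Alexandrov's theorem.

Inequality (15) gives "$\le$" in (3). For the converse, put $k_t=\kappa_D(z+th;X+tY)$, and choose geodesics $\varphi_t$ with $\varphi_t(0)=z+th$ and $k_t\varphi_t'(0)=X+tY$. Applying (15) to $\varphi_t$ we get
$$1\le k_t-t\operatorname{Re}\big(\tilde\varphi_t(0)\cdot Y+k_t\tilde\varphi_t'(0)\cdot h\big)+Ct^2.$$
Let $t\to0$ along a sequence for which $\varphi_t$ converges, and use Lemma 16. This proves (3). A locally Lipschitz function with a linear directional derivative is differentiable, which gives the last assertion. ∎

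*Proof of Theorem 7.* Constants may also depend on $V$. For an almost stationary $\varphi$ put $b=\tilde\varphi\cdot(V\circ\varphi)$. Then
$$\operatorname{Re}b'(0)=\int p\operatorname{Re}(\rho_z\cdot V)(\varphi^*)\,dm\ge c\,|\tilde\varphi(0)|\ge\frac c{|\varphi'(0)|}\ge c_0>0,$$
where $c_0$ depends only on $\rho$ and $V$. Apply this to $\varphi\big(\xi\frac{\lambda+r}{1+r\lambda}\big)$. By (4) we obtain
$$(1-r^2)\frac d{dr}\left(\frac{\operatorname{Re}\,\bar\xi b(r\xi)}{1-r^2}\right)\ge c_0.$$
Integrating and using (7), we get
$$\frac{c_0}2\log\frac{1+r}{1-r}\le\frac C{\delta(r\xi)}+\frac C{\delta(0)}.\tag{16}$$
Thus $\varphi$ is proper, and Corollary 4 gives the first assertion.

Fix a closed ball $L\subset D$. Let $\mathcal K$ be the set of pairs $(\varphi,\tilde\varphi)$, where $\varphi$ is a $\kappa$-geodesic with $\varphi(0)\in L$. By (16), condition (12) holds at every $\xi$ with $k$ bounded independently of $\varphi$. So these $\varphi$ are bounded in $C^\alpha(\bar E)$.

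Put $\theta=(\rho_z\cdot V)\circ\varphi$ on $\partial E$, so that $\operatorname{Re}\theta\ge c$. Let $B$ be holomorphic with $\operatorname{Im}B=\arg\theta$ on $\partial E$ and $\operatorname{Re}B(0)=0$. By Privalov's theorem, $B$ is bounded in $C^\alpha$. Since $e^{-B}b/\xi$ is real on $\partial E$, the uniformly bounded function $e^{-B}b$ is a polynomial of degree at most two. Hence $p=b/(\xi\theta)$ and $\tilde\varphi$ are bounded in $C^\alpha$. By Lemma 16, $\mathcal K$ is compact in
$$\mathcal A=\mathcal O(E,\mathbb C^{2n})\cap C^{\alpha/2}(\bar E).$$

Now let $\partial D$ be real analytic, and let $\varrho$ be the signed distance to it. Identify $\mathbb C^n$ with $\mathbb R^{2n}$, and for $z$ near $\partial D$ put
$$\mathcal R(z,\zeta)=\bar\zeta-\langle\bar\zeta,\nabla\varrho(z)\rangle\nabla\varrho(z)+\varrho(z)\nabla\varrho(z).$$
This real analytic mapping is a submersion along its zero set $\{z\in\partial D,\ \zeta\in\mathbb R\rho_z(z)\}$. By Theorem 13(a), that set is totally real where $\zeta\ne0$.

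The mapping $(f,\tilde f)\mapsto\mathcal R(f(\xi),\bar\xi\tilde f(\xi))$ is real analytic from a neighbourhood of $\mathcal K$ in $\mathcal A$ to $C^{\alpha/2}(\partial E,\mathbb R^{2n})$, and it vanishes on $\mathcal K$. By total reality, its derivative at a point of $\mathcal K$ has the form $v\mapsto\operatorname{Re}(\Gamma v)$ with a smooth $\Gamma:\partial E\to GL(2n,\mathbb C)$. Such a Riemann–Hilbert operator is Fredholm (see [V]). By the analytic implicit function theorem, the zero set is locally a real analytic subset of a finite-dimensional analytic submanifold of $\mathcal A$.

Cover $\mathcal K$ by finitely many small compact semianalytic pieces of this zero set, and let $Z$ be their union. If $(f,\tilde f)\in Z$, then $f(\bar E)\subset U$, $f(\partial E)\subset\partial D$ and $f(0)\in D$. Hence $f(E)\subset D$. Consequently, for each $s_0>0$,
$$\{(z,X,s):z\in L,\ \kappa_D(z;X)\le s\le s_0\}$$
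$$=\{(f(0),tf'(0),s):(f,\tilde f)\in Z,\ f(0)\in L,\ 0\le t\le s\le s_0\}.$$
The right side is a finite union of analytic images of compact semianalytic sets. So $\kappa_D$ is subanalytic. A continuous subanalytic function is real analytic outside a closed nowhere dense subanalytic set (see [BM]). ∎
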